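# Quantum Diffusion for Limit-Periodic Schrödinger Operators

Claude

*Autonomous unpublished manuscript*

# Abstract

We study how fast wave packets spread under limit-periodic Schrödinger operators in $L^2(\mathbb{R})$. For a dense set of limit-periodic potentials we prove that the motion is diffusive for all times. With an arbitrarily high energy cutoff, and on average over the starting point, the packet obeys a Gaussian upper bound and its $\kappa$-th moment is comparable to $t^{\kappa/2}$ for every $\kappa>0$. There is no time average and no logarithmic loss. The same holds with any exponent $\beta\in(0,1)$ in place of $1/2$, and we obtain arbitrarily weak diffusive potentials in every dimension. We first design the spectrum, a Cantor set of zero measure. We then show that a potential with this spectrum and randomly chosen phases is limit-periodic, and we read off the transport from its Lyapunov exponent.

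# Introduction

How far does a quantum particle travel in time $t$? Its state is $e^{-itH}\psi$, where

$$H=-\frac{d^2}{dx^2}+V.$$

By the RAGE theorem, the spectral type of $H$ decides whether the particle escapes. It does not determine the speed. In a perfect crystal the distance grows like $t$, and in a localized medium it stays bounded. In an ordinary conductor it should grow like $\sqrt t$. This is called *quantum diffusion*.

A potential is *limit-periodic* if it is a uniform limit of continuous periodic functions. Gan's thesis [15] shows that the discrete version of this class contains all three spectral types. Here we ask which speeds occur.

Let $J$ be a bounded open interval whose endpoints are not in $\sigma(H)$, and let $U_t(x,y)$ be the kernel of $e^{-itH}\chi_J(H)$. Thus $U_t(\cdot,y)$ is the packet with energy in $J$ that starts at $y$. We average over the starting point and set

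$$\rho_t(R)=\lim_{Y\to\infty}\frac1Y\int_0^Y\!\!\int_{|x-y|>R}|U_t(x,y)|^2\,dx\,dy,\qquad \langle|X|^\kappa\rangle(t)=\int_0^\infty \kappa R^{\kappa-1}\rho_t(R)\,dR .$$

These are the usual ergodic transport quantities; compare [16]. The total mass is $\rho_t(0)=\nu(J)$, where $\nu$ is the density of states measure.

**Main Theorem** (Quantum Diffusion)**.** *Let $0<\beta<1$ and $\varepsilon>0$. The following holds for a set of $V$ that is dense, in the uniform norm, among limit-periodic potentials. The potential is smooth with bounded derivatives, and $\sigma(H)$ is a Cantor set of zero measure. For every $J$ as above with $\nu(J)\ge\varepsilon$, there are $c,C>0$ such that for all $t\ge1$ and $R\ge 0$,*

$$\rho_t(R)\le C\exp\Big(-c\min\big\{(R/t^{\beta})^{\frac1{1-\beta}},\,R\big\}\Big),\qquad \rho_t(ct^\beta)\ge c. \tag{1}$$

*Consequently, for every $\kappa>0$,*

$$c_\kappa\, t^{\beta\kappa}\le\langle|X|^\kappa\rangle(t)\le C_\kappa\, t^{\beta\kappa},\qquad t\ge1. \tag{2}$$

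For $\beta=1/2$ the mean square displacement is comparable to $t$, and $\rho_t(R)\le Ce^{-cR^2/t}$ for $R\le t$.

**Corollary.** *For every $d\ge1$ and $0<\beta<1$ there are smooth limit-periodic potentials on $\mathbb{R}^d$ of arbitrarily small uniform norm for which* (1) *and* (2) *hold, with the energy cutoff $\chi_J(H)^{\otimes d}$.*

Indeed, take $V(x_1)+\dots+V(x_d)$ with $V$ small. The averaged distribution of the displacement is then a product measure.

Chapter 1 collects the tools and Chapter 2 contains the proof. We work in the continuum because we need the freedom to prescribe the spectrum. We do not treat the lattice, and we do not prove that $\langle X^2\rangle(t)/t$ converges. These questions are discussed in Chapter 3.

# Chapter 1

# An Invitation to Quantum Transport

Diffusion is expected for weakly disordered media in three dimensions. Erdős, Salmhofer and Yau [12] derived it on long time scales in a weak coupling limit. For one-dimensional ergodic models, several forms of intermediate transport are known for all times. Damanik and Tcheremchantsev [10] proved that it occurs for the Fibonacci operator, and the exponent of the fastest part of the packet was identified in [9]. For random polymers the exponents are known exactly [19], and they depend on the moment because only a vanishing part of the packet travels. For Jacobi matrices associated with Julia sets [4], there are bounds in terms of fractal dimensions [3]. We know of no published example of an almost periodic Schrödinger operator that satisfies (2) with $0<\beta<1$.

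Apart from Lemma 1.2, this chapter only recalls known results.

## 1.1 Ergodic Schrödinger Operators

Let $V$ be almost periodic. We write $\mathbb{E}$ for the Haar average over its hull, which equals the average over translates. In particular, $\rho_t(R)=\mathbb{E}\int_{|x|>R}|U_t(x,0)|^2dx$.

For $z=E+i\eta$ with $\eta>0$, let $u_\pm$ be the solutions of $Hu=zu$ that are square integrable at $\pm\infty$. Put

$$m_\pm=\pm\frac{u_\pm'}{u_\pm},\qquad N_+(x)=\int_x^\infty|u_+|^2,\qquad N_-(x)=\int_{-\infty}^x|u_-|^2 .$$

Let $G(z;x,y)$ be the Green function and $L(z)$ the Lyapunov exponent. Then, by [20, 21],

$$\operatorname{Im}m_\pm=\frac{\eta N_\pm}{|u_\pm|^2},\qquad G(z;x,x)=\frac{-1}{m_++m_-},\qquad \mathbb{E}\,\frac{\eta}{\operatorname{Im}m_\pm}=2L(z). \tag{1.1}$$

The function $L$ is nonnegative and subharmonic on $\mathbb{C}$, and it is positive and harmonic off $\sigma(H)$. Its Riesz measure is the density of states, and $L-\operatorname{Re}\sqrt{-z}$ is bounded.

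We also use the Combes–Thomas estimate. For $z$ in a compact subset of the resolvent set, and uniformly over the hull,

$$|G(z;x,y)|+|\partial_yG(z;x,y)|\le Ce^{-c|x-y|}. \tag{1.2}$$

Finally, $m_\pm$ and $G(\cdot\,;x,x)$ are Herglotz functions of $z$, and every Herglotz function $F$ obeys

$$|F'(z)|\le \operatorname{Im}F(z)/\operatorname{Im}z. \tag{1.3}$$

## 1.2 Finite-Gap Potentials

A *finite-gap set* is $\Sigma=[0,\infty)\setminus\bigcup_j(a_j,b_j)$, where the finitely many gaps have disjoint closures in $(0,\infty)$. Its components are called *bands*. The letter $I$ will denote a compact band.

Let $\omega(z,I)$ be the harmonic measure of $I$ in $\mathbb{C}\setminus\Sigma$, extended continuously to $z\in\Sigma$. The *Martin function* $M$ is continuous, vanishes on $\Sigma$, is harmonic elsewhere, and differs from $\operatorname{Re}\sqrt{-z}$ by a bounded function. Let $\nu$ be its Riesz measure. We also write $\nu$ for the vector $(\nu(I))_I$.

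A *divisor* is a choice of $\mu_j\in[a_j,b_j]$ and $\epsilon_j=\pm1$ for each gap, the sign being ignored at the endpoints. The divisors form a torus.

**Proposition 1.1.** *Each divisor determines a quasi-periodic potential $V$ with spectrum $\Sigma$ and Lyapunov exponent $M$, and the following hold.*

(i). *With $G(z)=G(z;0,0)$,*

$$G(z)=\frac1{2\sqrt{-z}}\prod_j\frac{z-\mu_j}{\sqrt{(z-a_j)(z-b_j)}},\qquad V(0)=\sum_j(a_j+b_j-2\mu_j).$$

(ii). *The Abel map*

$$\theta_I=\frac12\sum_j\epsilon_j\,\omega(\mu_j,I)\pmod 1$$

*is a diffeomorphism from the divisors onto $\prod_I\mathbb{R}/\mathbb{Z}$. Translating $V$ by $x$ sends $\theta$ to $\theta+x\nu$, and $d\mu_j/dx=-\epsilon_j/G'(\mu_j)$ while $\mu_j$ is inside its gap.*

(iii). *The spatial means $\bar G$ and $\bar V$ are given by the formulas in* (i)*, with the critical points $c_j$ of $M$ in place of $\mu_j$. We have $M=-\operatorname{Re}\int_0^z\bar G$. As $z\to-\infty$,*

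$$M(z)=|z|^{1/2}+\big(\tfrac12\bar V+o(1)\big)|z|^{-1/2},\qquad \omega(z,I)=(2\nu(I)+o(1))|z|^{-1/2}.$$

(iv). *If all gaps lie in $[0,A]$, then $\|V^{(n)}\|_\infty\le C_nA^{1+n/2}$.*

(v). *Up to additive constants, the periodic potentials of this kind are uniformly dense among continuous periodic functions.*

For (i)–(iii) see [17, 27]; the form of the Abel map is that of Sodin and Yuditskii. Part (iv) follows from Marchenko's bound for reflectionless potentials in a complex strip [22], applied to $V-A$; see also [18]. Part (v) is from [24].

We will work with the function

$$\Psi(\theta)=\sum_j\epsilon_jM(\mu_j).$$

**Lemma 1.2.** (a). *If $\theta$ is Haar distributed, then conditionally on the $\mu_j$ the signs $\epsilon_j$ are independent and uniform.*

(b). *$\frac{d}{dx}\Psi(\theta+x\nu)=\frac12(\bar V-V(x))$.*

(c). *If all gaps lie in $[0,A]$, $A\ge1$, and all bands have length at least $\delta$, then $|\partial\Psi/\partial\theta_I|\le C\sqrt A\,\log(2+A/\delta)$.*

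*Proof.* (a). The modulus of the Jacobian $\det(\frac12\epsilon_j\omega'(\mu_j,I))$ does not depend on the signs.

(b). The derivative equals $\sum_j\bar G(\mu_j)/G'(\mu_j)$. This is the sum of the residues of $\prod_j(z-c_j)/(z-\mu_j)$, which is $\sum_j(\mu_j-c_j)$.

(c). By continuity we may assume that each $\mu_j$ is inside its gap. The function $G-\bar G$ is real on $\mathbb{R}\setminus\Sigma$, imaginary on $\Sigma$, and $O(|z|^{-3/2})$. Hence

$$\Phi(z)=2\operatorname{Re}\int_{2A}^z(G-\bar G)$$

extends by reflection from $\mathbb{C}_+$ to a bounded harmonic function on $\mathbb{C}\setminus\Sigma$. It vanishes on the unbounded band and has a constant value $\Phi_I$ on each $I$. So $\Phi=\sum_I\Phi_I\,\omega(\cdot,I)$. Since $\Phi'(\mu_j)=2M'(\mu_j)$, we get $d\Psi=\sum_I\Phi_I\,d\theta_I$.

Let $x$ be the midpoint of $I$. Since $M=0$ on $\Sigma$, we have $\Phi_I=2\operatorname{Re}\int_{2A}^xG$. Integrate along the polygon with vertices $2A$, $2A+iA$, $x+iA$, $x$. The product formula gives

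$$|G(z)|\le |z|^{-1/2}\exp\Big(\frac12\int_{\text{gaps}}\frac{dt}{|t-z|}\Big).$$

This is at most $CA^{-1/2}$ on the first two sides and at most $CA\delta^{-3/2}$ on the third. By (1.3), on the third side we also have $|G(x+iy)|\le (A/y)|G(x+iA)|\le C\sqrt A/y$. Integrating the smaller of the two bounds gives the claim. □

## 1.3 Combs

A *comb* is the quadrant $\{\operatorname{Re}w>0,\ \operatorname{Im}w>0\}$ with vertical slits standing on the positive real axis removed. We assume that only finitely many slits exceed any given positive height. The following facts can be found in [13, 23].

**Proposition 1.3.** (i). *Let $\Pi$ be a comb with slits of height at most $h_*$. There is a conformal map $\Theta:\mathbb{C}_+\to\Pi$, continuous up to $\mathbb{R}$, with $\Theta(0)=0$ and $\Theta(z)\sim\sqrt z$ as $z\to-\infty$. Extend $M=\operatorname{Im}\Theta$ to $\mathbb{C}$ by symmetry. Then $M$ is subharmonic, it is harmonic off its zero set $\Sigma\subset[0,\infty)$, and*

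$$0\le M(z)-\operatorname{Re}\sqrt{-z}\le h_*. \tag{1.4}$$

*The gaps of $\Sigma$ correspond to the slits, and the height of a slit is the maximum of $M$ on its gap. The Riesz measure of $M$ satisfies $\nu([0,x])=\operatorname{Re}\Theta(x)/\pi$.*

(ii). *Combs with finitely many slits correspond to finite-gap sets, whose endpoints depend continuously on the positions and heights of the slits. For a potential of period $1$, the slits stand at multiples of $\pi$.*

(iii). *Let $K\subset\mathbb{R}$ be a compact set of capacity one, with continuous Green function $g$ and equilibrium measure $\nu_K$. Then $\Theta_K(z)=\pi+i\int\log(z-t)\,d\nu_K(t)$ maps $\mathbb{C}_+$ conformally onto a half-strip $(0,\pi)\times(0,\infty)$ with one slit removed for each gap of $K$, and $\operatorname{Im}\Theta_K=g$.*

We write $\Pi_K$ for the image in (iii).

# Chapter 2

# Transport Properties of Limit-Periodic Schrödinger Operators

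The two extreme speeds are well understood for limit-periodic operators. Very fast periodic approximation gives ballistic motion [14, 29]. Pöschel's lattice examples [26] are localized, uniformly over the hull [15], and pure point spectrum is dense on the lattice [8]. Avila's method [2] gives zero-measure spectrum generically, also in the continuum [7]. See [6] for a survey.

The density results just quoted pass from one period to a vastly larger one, and they do not determine the motion at the times in between. To obtain (2) we must control every length scale. We therefore prescribe the spectrum and reconstruct the potential. The inverse theories of Pastur and Tkachenko [25] and of Sodin and Yuditskii [27] give almost periodicity for certain spectra of positive measure. Our spectra have measure zero, and we use random phases instead.

Throughout the chapter we fix $\beta$ and put $\alpha=1/\beta$ and $\gamma=\alpha-1$.

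## 2.1 Cantor Sets

Roughly speaking, a piece of the spectrum with density of states $1/q$ and width $w$ carries a particle over distance $q$ in time $1/w$. So we want $w$ to be about $q^{-\alpha}$.

Let $P$ be a large integer. Call a sequence $(p_n)_{n\ge0}$ of positive powers of $P$ *admissible* if $p_0=P$ and $p_n^{1/20}\le p_{n+1}\le p_n^{20}$. Put $q_0=1$ and $q_{n+1}=p_nq_n$.

**Theorem 2.1** (Cantor Sets)**.** *There are $P,c,C$, depending only on $\beta$, with the following property. For every admissible sequence there is a Cantor set $K\subset[-3,3]$ of measure zero and capacity one, with continuous Green function $g$. It has nested partitions into $q_n$ pieces, with disjoint convex hulls $I_s$, $s\in S_n$, such that:*

(i). *Each piece has equilibrium measure $1/q_n$, and $q_{n+1}^{-C}\le|I_s|\le Cq_n^{-\alpha}$.*

(ii). *$g\le C(\log p_n)/q_{n+1}$ on $I_s$.*

(iii). *There are univalent maps $f_s:\{|\zeta|\le20\}\to\{|z|\le25\}$, $s\in S_n$, with disjoint images, such that $I_s\subset f_s([-3,3])$ and $g\ge1/q_n$ on $f_s(\{|\zeta|=10\})$.*

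(iv). *If $0<\eta\le1$ and $|\operatorname{Im}z|\ge\eta$, there is a polynomial $F$ of degree at most $C\eta^{-\beta}$ with $|F|\le1$ on $K$ and $|F(z)|\ge4$.*

(v). *If $p_n=P$, then at least half of the $I_s$ contain a diameter of a disc of radius $cq_n^{-\alpha}$ on which $g\le6/q_n$.*

**Remark 2.2.** *Cantor sets built by composing polynomials appear in [1, 4]. Adjusting a Cantor set scale by scale to control its harmonic measure is the method of [11], and [5] reaches all dimensions below $1/2$. Those sets are Ahlfors regular. Tolsa [28] proved that on Ahlfors regular subsets of the line of dimension in $[1/2,1)$, harmonic measure has smaller dimension than the set. Accordingly, we allow some of our pieces to be much too short.*

*Proof of Theorem 2.1.* Below, $o(1)$ tends to zero as $P\to\infty$, uniformly in everything but $\beta$. Put

$$W_n=q_n^{-1}(P/q_{n+1})^\gamma,\qquad \chi_n=p_n^{-\gamma/4}.$$

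Starting from $\Delta_0(z)=z$, we construct monic polynomials $\Delta_n$ of degree $q_n$, with a set $S_n$ of $q_n$ real zeros. The *widths* $w_s=1/|\Delta_n'(s)|$ will satisfy

$$w_s\le W_n,\qquad \sum_{t\in S_n\setminus\{s\}}\frac{w_t}{|t-s|}\le\chi_n\qquad(s\in S_n). \tag{2.1}$$

*Step 1: inverse branches.* Assume (2.1). Then $w_s,w_t\le\chi_n|s-t|$, and the partial fraction expansion of $1/\Delta_n$ gives

$$\Delta_n(z)=(1+o(1))\,\Delta_n'(s)(z-s),\qquad |z-s|\le50w_s .$$

So $\Delta_n$ has an inverse branch $f_s$ on $|\zeta|\le20$, real on the real axis, with $f_s(0)=s$ and $f_s'=(1+o(1))/\Delta_n'(s)$. The branches have disjoint images, and hence

$$\Delta_n(z)-\zeta=\prod_{t\in S_n}(z-f_t(\zeta)). \tag{2.2}$$

Write $D_s=f_s(\{|\zeta|\le10\})$.

*Step 2: the next polynomial.* Write $p=p_n$, and put $\vartheta_k=(2k-1)\pi/(2p)$ and $x_k=2\cos\vartheta_k$ for $1\le k\le p$. Define

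$$\lambda_s=\max\Big\{p_{n+1}^{\gamma/2},\ \frac{2w_s}{pW_{n+1}}\Big\},\qquad r_s=\lambda_s^{1/p}.$$

The zeros of $\Delta_{n+1}$ are the points $s_k=f_s(r_sx_k)$, which we call the *children* of $s$. Since $W_n/(pW_{n+1})=p_{n+1}^\gamma$, we have $\lambda_s\le2p_{n+1}^\gamma$. Hence $r_s=1+O(p^{-1}\log p)$.

Let $Y_s(\zeta)=\prod_k(\zeta-r_sx_k)$, so that $Y_s(2r_s\cos\vartheta)=2\lambda_s\cos p\vartheta$. For $z\in D_s$, (2.2) gives

$$\Delta_{n+1}(z)=Y_s(\Delta_n(z))\prod_{t\ne s}\prod_k\frac{z-f_t(r_tx_k)}{z-f_t(r_sx_k)}=(1+o(1))\,Y_s(\Delta_n(z)). \tag{2.3}$$

Indeed, each factor is $1+O(p^{-1}(\log p)\,w_t/|t-s|)$, and $\chi_n\log p=o(1)$. Differentiating at $s_k$, we find

$$w_{s_k}=(1+o(1))\,\frac{w_s\sin\vartheta_k}{p\lambda_s}. \tag{2.4}$$

This is at most $W_{n+1}$ by the choice of $\lambda_s$.

For the second part of (2.1), use the elementary inequality $\sin\vartheta_l/|x_k-x_l|\le p/|k-l|$. It shows that the other children of $s$ contribute at most $C(\log p)/\lambda_s$ to the sum at $s_k$. The children of the remaining points contribute at most $4\chi_np_{n+1}^{-\gamma/2}$. The total is below $\chi_{n+1}$ for large $P$, which completes the induction. Note that (2.4) also gives $w_s\ge q_{n+1}^{-3-\gamma}$ for $s\in S_n$.

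*Step 3: the set $K$.* The set $D_{s_k}$ lies within $11w_{s_k}$ of $s_k$, while $2-|x_k|\ge\sin^2\vartheta_k\ge p^{-1}\sin\vartheta_k$. By (2.4), therefore, $D_{s_k}\subset f_s(\{|\zeta|\le2r_s\})$. Put

$$K=\bigcap_n\bigcup_{s\in S_n}D_s,$$

with pieces $K\cap D_s$. This is a Cantor subset of $[-3,3]$, and it has measure zero since $q_nW_n\to0$. We have

$$[s-w_s,s+w_s]\subset I_s\subset f_s([-2r_s,2r_s]).$$

Let $g_n=q_n^{-1}\log^+(|\Delta_n|/10)$, the Green function of $\bigcup_sD_s$. By (2.3), $g_{n+1}\le3/q_n$ on $D_s$ and $g_{n+1}\ge1/q_n$ on $\partial D_s$. The maximum principle gives $0\le g_{n+1}-g_n\le3/q_n$ everywhere. So $g_n$ increases uniformly to the Green function $g$ of $K$, the capacity is one, and

$$0\le g-g_n\le6/q_n. \tag{2.5}$$

For $j\ge n$, the set $D_s$ contains the fraction $1/q_n$ of the zeros of $\Delta_j$. This proves (i) and (iii). On $I_s$ we have $|\Delta_{n+1}|\le3\lambda_s$, so (2.5) at level $n+1$ proves (ii).

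*Step 4: proof of* (iv). Choose $n$ with $q_{n+1}^{-\alpha}\le\eta\le q_n^{-\alpha}$, and let $\zeta=\Delta_n(z)$. If $|\zeta|\le20$, then $z=f_s(\zeta)$ for some $s$, and so $\eta\le2W_n|\operatorname{Im}\zeta|$. In every case,

$$\operatorname{dist}(\zeta,[-3,3])\ge\tfrac12\min\{1,\eta/W_n\},$$

whereas $\Delta_n(K)\subset[-3,3]$. We can thus take $F=T_j(\Delta_n/3)$, where $T_j$ is a Chebyshev polynomial of degree $j\le C(1+W_n/\eta)$. The degree of $F$ is at most $C(q_n+q_{n+1}^{-\gamma}/\eta)\le C\eta^{-\beta}$.

*Step 5: proof of* (v). Put $y_s=W_n/w_s$. By (2.4),

$$y_{s_k}\le(1+o(1))\max\{P^{-\gamma/2}y_s,\,2\}/\sin\vartheta_k .$$

The mean of $(\sin\vartheta_k)^{-1/2}$ over $k$ is at most $3$. So the mean $Z_n$ of $\sqrt{y_s}$ over $S_n$ satisfies $Z_{n+1}\le4(P^{-\gamma/4}Z_n+\sqrt2)$. For large $P$ this gives $Z_n\le12$ for all $n$. Hence $w_s\ge W_n/576$ for at least half of the $s$.

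If $p_n=P$, then $W_n=q_n^{-\alpha}$. By (2.5), $g\le6/q_n$ on the disc $|z-s|\le w_s$. This proves (v). □

## 2.2 The Spectrum

Fix $P$ as in Theorem 2.1. Let $V_0$ be a finite-gap potential of period $1$ whose spectrum starts at $0$. Choose an integer $N\ge1$ such that its slits stand in $(0,\pi N)$. Let $k_0$ be large, and for $k\ge k_0$ put

$$Q_k=P^{20^{4k}},\qquad m_k=Q_k^{-1000}.$$

In this section and the next, constants may depend on $\beta$ and $V_0$, but not on $k$ or $k_0$.

*Windows.* Call $[0,\pi N]$ block $k_0$, and call the following intervals of length $\pi$ blocks $k_0+1,k_0+2,\dots$. Cut block $k$ into intervals of length $\pi m_k$. These are the *windows*, and $m_k$ is their *mass*. Give them the types $1$ and $2$ alternately.

*Pauses.* To a window of mass $m$ in block $k$ we attach an admissible sequence. Write $\ell_n=q_n/m$, which is a power of $P$. We set $p_n=P$ except during pauses. A *pause of order $r$* starts when $\log_P\ell_n=20^{r-1}$. It consists of $2r-1$ steps, in which $\log_Pp_n$ takes the values

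$$20,\ 20^2,\ \dots,\ 20^r,\ \dots,\ 20^2,\ 20 .$$

The middle step is its *peak*. For each $j>k$, a window of type $1$ makes a pause of order $4j$, and a window of type $2$ makes one of order $4j+2$. Summing geometric series, we get

$$20^{r-1}\le\log_P\ell_n\le2\cdot20^r\ \text{ from the start to the end of the pause},\qquad \ell_n\le p_n^{1/9}\ \text{ at its peak}. \tag{2.6}$$

The peaks supply the separation of scales that will make the potential limit-periodic. During a pause a window falls behind the rate $t^\beta$. By (2.6), however, *the two types never pause at the same length scale*.

*The comb.* Let $K$ be the Cantor set attached to the window $[a,a+\pi m]$ by Theorem 2.1. Above this window, let $\Pi$ coincide with $a+m\Pi_K$. Between adjacent windows of masses $m$ and $m'$, put a slit of height $5\max\{m,m'\}$. Where $V_0$ has a slit, use that slit instead; it is taller when $k_0$ is large. Let $\Theta,M,\Sigma,\nu$ be given by Proposition 1.3.

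**Lemma 2.7** below will show that $\Sigma$ carries a limit-periodic function with the required properties. We first describe the geometry of $\Sigma$.

**Lemma 2.3.** *For each window, $\varphi=\Theta^{-1}(a+m\Theta_K)$ extends to a univalent map on $|z|<90$, real on the real axis, with $M\circ\varphi=mg$. The set $\Sigma$ is the locally finite union of the sets $\varphi(K)$. For a window in block $k$, we have $|\varphi'|\ge m^Ce^{-Ck}$ on $|z|\le25$.*

*Proof.* Since $g\le\log(|z|+3)<5$ for $|z|<90$, the map $a+m\Theta_K$ sends $(-90,90)$ into $\partial\Pi$. The first two statements follow by reflection.

For the last, (1.4) implies that $\Theta(z)-\sqrt z$ is bounded on the positive imaginary axis. So for a large constant $y$, the point $\Theta(iy)$ lies in a fixed compact subset of the quadrant, above all slits.

The point $a+m\Theta_K(20i)$ is at distance at least $cm$ from $\partial\Pi$. It lies above the slits inside its window, which have height at most $m\log 6$. Also, $\Pi$ contains the half-strip $(\pi j,\pi j+\pi)\times(5m,\infty)$ above this window. The two points can therefore be joined in $\Pi$ by a Harnack chain of $O(\log(1/m)+k)$ discs.

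Harnack's inequality for $\operatorname{Im}\Theta^{-1}$ gives $\operatorname{Im}\varphi(20i)\ge m^Ce^{-Ck}$. Now apply Koebe's distortion theorem. □

We define finite-gap sets $\Sigma_{k_0}\supset\Sigma_{k_0+1}\supset\cdots$ with intersection $\Sigma$. To obtain $\Sigma_k$, fill in all gaps of $\Sigma$ except the following:

- the gaps that belong to the slits of $V_0$;
- for each window in a block $j<k$, the gaps at its ends and the gaps between the intervals $\varphi(I_s)$, $s\in S_n$, where $n$ is the peak of its pause of order $4k$ or $4k+2$.

Objects belonging to $\Sigma_k$ carry the subscript $k$. For $k>k_0$, the compact bands of $\Sigma_k$ are the intervals $I=\varphi(I_s)$. They satisfy

$$\nu(I)=1/\ell_I,\qquad \ell_I\le Q_k^{45},\qquad \ell_I\text{ a power of }P. \tag{2.8}$$

Their total mass is at most $N+k$. For $k=k_0$, the numbers $\nu(I)$ are the same integers as for $V_0$.

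For a compact band $I$ and an arbitrary band $B$ of $\Sigma_k$, put

$$r_I(z)=\omega_{k+1}(z,I\cap\Sigma_{k+1})-\omega_k(z,I),\qquad h_B=\sup_BM .$$

**Lemma 2.4.** (a). *The gaps of $\Sigma_k$ lie in $[0,C\log Q_k]$. For $k>k_0$, its bands have length at least $Q_k^{-C}$.*

(b). *The heights $h$ of the slits of $\Pi$ satisfy $\sum h^{5/4}\le C$.*

(c). *There are numbers $c(B,I)\ge0$ such that $|r_I|\le c(B,I)\,M$ on $B$, and*

$$\sum_B\Big(1+\sum_Ic(B,I)\Big)h_B^{3/8}\le CQ_k^{-1/7}. \tag{2.9}$$

*Proof.* (a). Jensen's formula and (1.4) give $\nu([0,x])\log x\ge c\sqrt x-C$ for $x\ge2$. At the last gap of $\Sigma_k$ we have $\nu([0,x])\le N+k$, so $x\le Ck^3\le C\log Q_k$. The bound on the bands follows from Lemma 2.3, Theorem 2.1(i) and (2.6).

(b). By Theorem 2.1(ii), a window of mass $m$ contributes at most

$$Cm^{5/4}\Big(1+\sum_nq_{n+1}^{-1/4}(\log q_{n+1})^{5/4}\Big)\le Cm^{5/4}.$$

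Block $k$ contains at most $N/m_k$ windows, and $V_0$ has finitely many slits.

(c). We use $M$ as a barrier; it is nonnegative and harmonic off $\Sigma_{k+1}$. Let $k>k_0$ first.

*Compact bands.* Let $B=\varphi(I_s)$, and let $\Gamma_B=\varphi(f_s(\{|\zeta|=10\}))$. This curve separates $B$ from the rest of $\Sigma_k$, and $M\ge1/\ell_B$ on it. Fix $z_B\in\Gamma_B$.

Harnack's inequality in $3<|\zeta|<20$ gives $\omega_{k+1}(\cdot,I)\le C\omega_{k+1}(z_B,I)$ on $\Gamma_B$. By the maximum principle inside $\Gamma_B$, on $B$ we have

$$|r_I|\le C\omega_{k+1}(z_B,I)\,\ell_BM\quad(I\ne B),\qquad |r_B|\le\ell_BM .$$

So we may take $\sum_Ic(B,I)\le C\ell_B$.

The bands of one type share a peak value $p\ge Q_k$ and a value $\ell_B\le p^{1/9}$. There are at most $(N+k)\ell_B$ of them, and $h_B\le C(\log p)/p$. They contribute at most

$$C(N+k)\,p^{2/9}\big((\log p)/p\big)^{3/8}\le CQ_k^{-1/7}$$

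to (2.9).

*The unbounded band.* The maximum principle outside $\Gamma_I$ allows $c(B,I)=\ell_I$. By (2.8), $\sum_I\ell_I\le(N+k)Q_k^{90}$. Since $h_B\le5Q_k^{-1000}$, this band contributes less than $CQ_k^{-1}$.

*The case $k=k_0$.* The number of bands is fixed, and $h_B\le5m_{k_0}$. Each $I$ is separated from the other bands by a closed curve on which $M\ge c$. To obtain it, join the tips of the two adjacent slits by a path in $\Pi$ that goes up, across and down, then pull back by $\Theta$ and reflect. For the first band, start from the imaginary axis. So we may take $c(B,I)=C$. □

**Lemma 2.5.** (a). *For any points $\mu_j$, one in each closed gap of $\Sigma_{k+1}$,*

$$\sum_I\Big(\sum_jr_I(\mu_j)^2\Big)^{1/2}+\Big(\sum_j(M_{k+1}-M_k)(\mu_j)^2\Big)^{1/2}\le CQ_k^{-1/7}.$$

(b). *$\sum_I|\nu_k(I)-\nu(I)|+|\bar V_{k+1}-\bar V_k|\le CQ_k^{-1/7}\log Q_k$.*

(c). *As $k_0\to\infty$, the endpoints of $\Sigma_{k_0}$ converge to those of the spectrum of $V_0$.*

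*Proof.* (a). The functions $r_I$ and $M-M_k$ are bounded and harmonic off $\Sigma_k$. So they are the integrals of their boundary values against $\omega_k(z,\cdot)$. In particular,

$$\int_BM\,d\omega_k(z,\cdot)\le\min\{M(z),h_B\}.$$

It follows that

$$|r_I|\le\sum_Bc(B,I)\min\{M,h_B\},\qquad 0\le M_{k+1}-M_k\le M-M_k\le\sum_B\min\{M,h_B\}. \tag{2.10}$$

By Lemma 2.4(b), $\sum_j\min\{M(\mu_j),h_B\}^2\le Ch_B^{3/4}$. Now use the triangle inequality in $\ell^2$ and (2.9).

(b). Suppose $u$ is bounded and continuous, harmonic off $[0,\infty)$, and zero on $[A,\infty)$. Comparison with the harmonic measure of $[0,A]$ gives $|u(z)|\le\|u\|_\infty\sqrt{A/|z|}$ for $z<0$.

Apply this to $r_I$ and to $M_{k+1}-M_k$, with $A=C\log Q_k$. By Proposition 1.1(iii), (2.9) and (2.10),

$$\sum_I|\nu_{k+1}(I)-\nu_k(I)|+|\bar V_{k+1}-\bar V_k|\le CQ_k^{-1/7}\log Q_k .$$

By (2.10), $M_j\to M$ uniformly, so $\nu_j(I)\to\nu(I)$. Summing over the levels $j\ge k$ proves (b).

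(c). By (b) and (2.10), the positions and heights of the slits of $\Sigma_{k_0}$ converge to those of $V_0$. Apply Proposition 1.3(ii). □

## 2.3 Limit-Periodicity

**Theorem 2.6** (Limit-Periodicity)**.** *Let $\delta>0$. If $k_0$ is large enough, there is a smooth limit-periodic $V$ with bounded derivatives, such that $\|V-V_0\|_\infty<\delta$ and $L=M$. Its spectrum is $\Sigma$ and its density of states is $\nu$.*

Let $\mathbb{T}_k$ be the torus of phases of $\Sigma_k$. Define $\pi_k:\mathbb{T}_{k+1}\to\mathbb{T}_k$ by

$$(\pi_k\theta)_I=\sum_{I'\subset I}\theta_{I'}-\frac{n_I}2 ,$$

where $I'$ runs over the bands of $\Sigma_{k+1}$ in $I$, and $n_I$ is the number of gaps of $\Sigma_{k+1}$ in $I$. These maps preserve Haar measure and commute with the flows $\theta\mapsto\theta+x\nu$. So the inverse limit $\mathbb{T}$ carries a probability measure $\mathbb{P}$ that is invariant under this flow.

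We regard each $\Psi_k$ as a function on $\mathbb{T}$. The flow uses the rational vector $\nu$ in place of $\nu_k$. By (2.8), $x\mapsto\Psi_k(\theta+x\nu)$ is therefore periodic, with a period that is a power of $P$ and at most $Q_k^{45}$.

By Lemmas 1.2(c), 2.4(a) and 2.5(c),

$$|\partial\Psi_k/\partial\theta_I|\le C(\log Q_k)^{3/2},\qquad k\ge k_0. \tag{2.11}$$

**Lemma 2.7.** *Let $\mathcal{G}$ be the flow-invariant set of $\theta\in\mathbb{T}$ such that*

$$\sup_x|\Psi_{k+1}(\theta+x\nu)-\Psi_k(\theta+x\nu)|\le2Q_k^{-1/8}\quad\text{for all }k\ge k_0 .$$

*Then $\mathbb{P}(\mathcal{G})\to1$ as $k_0\to\infty$.*

*Proof.* Let $\theta\in\mathbb{T}_{k+1}$ have the divisor $(\mu_j,\epsilon_j)$. Restrict this divisor to the gaps of $\Sigma_k$, and let $\theta'\in\mathbb{T}_k$ be the Abel image of the restriction. On each discarded gap, $M_k=0$ and $\omega_k(\cdot,I)$ is the indicator function of $I$. Therefore

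$$(\pi_k\theta)_I-\theta'_I=\frac12\sum_j\epsilon_jr_I(\mu_j)\pmod1,\qquad \Psi_{k+1}(\theta)-\Psi_k(\theta')=\sum_j\epsilon_j(M_{k+1}-M_k)(\mu_j).$$

There are at most $CQ_k^{46}$ such sums. Condition on the $\mu_j$ and use Lemma 1.2(a). By Hoeffding's inequality, each sum exceeds in modulus $\log Q_k$ times the $\ell^2$ norm of its coefficients with probability at most $2e^{-(\log Q_k)^2/2}$.

If none does, then Lemma 2.5(a) and (2.11) give

$$|\Psi_{k+1}(\theta)-\Psi_k(\pi_k\theta)|\le C(\log Q_k)^{5/2}Q_k^{-1/7}\le Q_k^{-1/8}.$$

Apply this to $\theta+x\nu$, with $x$ in a $Q_k^{-1}$-net of one common period. The net has at most $Q_k^C$ points, and (2.11) handles the remaining $x$. Hence

$$1-\mathbb{P}(\mathcal{G})\le\sum_{k\ge k_0}Q_k^Ce^{-(\log Q_k)^2/2},$$

which tends to zero. □

*Proof of Theorem 2.6.* *Step 1: the potential.* Let $\theta\in\mathcal{G}$. Then $\psi(x)=\lim_k\Psi_k(\theta+x\nu)$ is limit-periodic. For $y\in\mathbb{R}$ put

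$$\psi_{k,y}(x)=\Psi_k\big(\theta+y\nu+(x-y)\nu_k\big),\qquad V_{k,y}=\bar V_k-2\psi_{k,y}' .$$

By Lemma 1.2(b), $V_{k,y}$ is a finite-gap potential with spectrum $\Sigma_k$. By Lemma 2.5(b) and (2.11),

$$|\psi_{k,y}(x)-\psi(x)|\le C(1+|x-y|)\,Q_k^{-1/8}.$$

By Proposition 1.1(iv), each derivative of $\psi_{k,y}$ is bounded by a power of $\log Q_k$. On $[y-R,y+R]$, $R\ge1$, apply the interpolation inequality

$$\|f^{(n)}\|_\infty\le C_n\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|f^{(2n)}\|_\infty^{1/2}\big)$$

to $f=\psi_{k+1,y}-\psi_{k,y}$. It gives $\|f^{(n)}\|_\infty\le C_{n,R}\,Q_k^{-1/20}$, uniformly in $y$.

So $\psi$ is smooth with bounded derivatives. Define

$$V=\lim_k\bar V_k-2\psi'.$$

This potential is limit-periodic, because $\psi'$ is a uniform limit of difference quotients of $\psi$. Moreover, $V_{k,0}\to V$ locally uniformly, and

$$|V(y)-V_{k_0,y}(y)|\le CQ_{k_0}^{-1/20}\quad\text{for all }y. \tag{2.12}$$

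Local uniform convergence implies strong resolvent convergence. Hence $\sigma(H)\subset\bigcap_k\Sigma_k=\Sigma$.

*Step 2: the Lyapunov exponent.* Write $L_\theta$ for the Lyapunov exponent of $V$. The Weyl functions of $V_{k,0}$ converge to those of $V$. By (1.1), stationarity and Fatou's lemma,

$$\int_{\mathcal{G}}L_\theta(z)\,d\mathbb{P}\le\liminf_kM_k(z)=M(z),\qquad z\notin\mathbb{R}.$$

The sub-mean value inequality on small discs extends this to real $z$. Since $M=0$ on $\Sigma$, Fubini's theorem shows that, for almost every $\theta\in\mathcal{G}$, $L_\theta$ vanishes almost everywhere on $\Sigma$ with respect to harmonic measure.

The function $L_\theta-M$ is bounded, upper semicontinuous, and harmonic off $\Sigma$. It is thus at most the harmonic extension of its values on $\Sigma$, which is zero. So $0\le L_\theta\le M$. Now $M-L_\theta$ is bounded, harmonic off $\Sigma$, and tends to zero on $\Sigma$. Hence $L_\theta=M$, which also identifies the spectrum and the density of states.

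*Step 3: closeness to $V_0$.* Let $\theta_0$ be the phase of $V_0$. The number $V_{k_0,y}(y)$ is given by the trace formula of Proposition 1.1(i), for the set $\Sigma_{k_0}$ at the phase $\theta+y\nu$. The number $V_0(y)$ is given by the same formula, for the spectrum of $V_0$ at the phase $\theta_0+y\nu$.

The trace formula is jointly continuous in the endpoints and the phase. By Lemma 2.5(c) and (2.12), there is a neighborhood $\mathcal{U}$ of $\theta_0$, independent of $k_0$, with the following property. For large $k_0$, we have $\|V-V_0\|_\infty<\delta$ whenever $\theta\in\mathcal{G}$ projects into $\mathcal{U}\subset\mathbb{T}_{k_0}$. By Lemma 2.7, these $\theta$ have positive probability for large $k_0$. Choose one of them for which Step 2 holds. □

## 2.4 Quantum Diffusion

The following criterion does not depend on the construction above.

**Theorem 2.8** (Transport Criterion)**.** *Let $V$ be almost periodic, and let $J$ be a bounded open interval with endpoints outside $\sigma(H)$. Assume:*

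(U). *For $E\in J$, $0<\eta\le1$, $\ell\ge0$ and every element of the hull, $N_\pm(\pm\ell)\le4e^{-c\ell\eta^\beta}N_\pm(0)$.*

(L). *There is a sequence $\eta_j\downarrow0$, with $\eta_j/\eta_{j+1}$ bounded, such that $L(E+i\eta_j)\le C_0\eta_j^\beta$ on a subset of $J$ of measure at least $c\eta_j^{1-\beta}$.*

*Then* (1) *and* (2) *hold.*

As in [10], we pass from time averages to Green functions by Plancherel's theorem. The first lemma will remove the time average.

**Lemma 2.9.** *The function $D(t)=\langle X^2\rangle(t)^{1/2}$ is locally bounded and subadditive, and*

$$\rho_t(4R)\le\frac{20}t\int_0^t\rho_s(R)\,ds .$$

*Proof.* By a contour integral and (1.2), the kernel of $U_t$ decays exponentially, locally uniformly in $t$. For covariant operators put $\|A\|_2^2=\mathbb{E}\int|A(x,0)|^2dx$. Stationarity gives $\|A^*\|_2=\|A\|_2$, and so $\|AB\|_2$ and $\|BA\|_2$ are at most $\|B\|\,\|A\|_2$. Since $D(t)=\|[X,U_t]\|_2$, subadditivity follows from the Leibniz rule.

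Let $B_t$ have the kernel $U_t(x,y)\,\phi((x-y)/R)$, where $\phi$ is the trapezoid equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Then $\|U_t-B_t\|_2^2\le\rho_t(R)$. Also $\|B_t\|\le3$, because $\phi$ is the Fourier transform of a measure of total variation at most $3$.

The kernel of $B_{t-s}B_s$ vanishes for $|x-y|>4R$, and

$$U_t-B_{t-s}B_s=(U_{t-s}-B_{t-s})U_s+B_{t-s}(U_s-B_s).$$

Hence $\rho_t(4R)\le2\rho_{t-s}(R)+18\rho_s(R)$. Average over $s\in[0,t]$. □

The lower bound rests on

$$\tau(x)=\frac{\operatorname{Im}m_+\operatorname{Im}m_-}{|m_++m_-|^2},$$

which plays the role of a transmission coefficient through the point $x$.

**Lemma 2.10.** *Assume* (U)*. If $E\in J$, $\eta$ is small, and $L(E+i\eta)\le C_0\eta^\beta$, then $\mathbb{E}\,\tau(0)\ge c$ at $z=E+i\eta$.*

*Proof.* Put $\ell=\eta^{-\beta}$. At the energy $E+iy$, let $s_\pm=y/\operatorname{Im}m_\pm$ and $S_\pm(y)=\int_0^\ell s_\pm\,dx$. By (1.1),

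$$S_+(y)=\log\frac{N_+(0)}{N_+(\ell)}=-2\int_0^\ell\operatorname{Re}m_+\,dx+\log\frac{\operatorname{Im}m_+(0)}{\operatorname{Im}m_+(\ell)} .$$

Write $G=G(z;x,x)$. The Riccati equation gives the identity $\partial_zm_+=G+\partial_x(G\,\partial_zm_+)$; compare [20]. By (1.3), both $|yG\,\partial_zm_+|$ and $|y\,\partial_y\log\operatorname{Im}m_+|$ are at most $1$. Hence

$$yS_+'(y)\le2\int_0^\ell y\operatorname{Im}G\,dx+6 .$$

Put $\mathcal{W}=\int_0^\ell\eta\operatorname{Im}G(E+i\eta;x,x)\,dx$. By (1.3), $\operatorname{Im}G(E+iy)/y$ decreases in $y$. So for $A>1$,

$$S_+(A\eta)-S_+(\eta)\le(2A^2\mathcal{W}+6)\log A. \tag{2.13}$$

By (1.1) and Markov's inequality, $S_+(\eta)+S_-(\eta)\le8C_0$ with probability at least $1/2$. By (U), we always have $S_+(A\eta)\ge cA^\beta-\log4$ when $A\eta\le1$. Fix $A$ so large that

$$cA^\beta-\log4-8C_0-6\log A\ge1 .$$

On the event above, (2.13) then gives $\mathcal{W}\ge(2A^2\log A)^{-1}$.

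At the energy $E+i\eta$, (1.1) gives $\eta\operatorname{Im}G=\tau\cdot(s_++s_-)$. Since the Wronskian is constant, $\tau(x)$ is a constant multiple of $N_+(x)N_-(x)$. So $\tau(x)\le\tau(0)e^{S_-(\eta)}$ on $[0,\ell]$. On the same event, therefore, $\mathcal{W}\le8C_0e^{8C_0}\tau(0)$. The lemma follows. □

*Proof of Theorem 2.8.* Let $G^J$ be the kernel of $(H-z)^{-1}\chi_J(H)$. For $0<\eta\le1$ put

$$a_\eta(x)=2\eta\int_0^\infty e^{-2\eta t}|U_t(x,0)|^2dt=\frac\eta\pi\int_{\mathbb{R}}|G^J(E+i\eta;x,0)|^2dE,$$

$$b_\eta(x)=\frac\eta\pi\int_J|G(E+i\eta;x,0)|^2dE .$$

For $E\in J$ we have $G-G^J=\frac1{2\pi i}\oint G(\zeta)(\zeta-z)^{-1}d\zeta$, on a fixed contour that surrounds $\bar J+i[0,1]$ and no other part of the spectrum. By (1.2) this is $O(e^{-c|x|})$. For $E\notin J$, a contour around $\sigma(H)\cap J$ with real part in $J$ gives $G^J=O(e^{-c|x|}/(1+|E|))$. Therefore

$$a_\eta\le2b_\eta+C\eta e^{-c|x|},\qquad b_\eta\le2a_\eta+C\eta e^{-c|x|}. \tag{2.14}$$

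*Upper bound.* On each half-line, $G(z;\cdot,0)$ is a multiple of $u_\pm$. Also $\eta\int|G(z;x,0)|^2dx=\operatorname{Im}G(z;0,0)$. So (U) gives

$$\int_{|x|>R}b_\eta\,dx\le\frac4\pi e^{-cR\eta^\beta}\int_J\operatorname{Im}G(E+i\eta;0,0)\,dE\le Ce^{-cR\eta^\beta}.$$

By (2.14) and Lemma 2.9,

$$\rho_t(R)\le C\exp(2\eta t-c_1R\eta^\beta),\qquad 1/t\le\eta\le1 .$$

Choose $\eta=\min\{1,(c_1R/4t)^{1/(1-\beta)}\}$. If $\eta\ge1/t$, we obtain the first inequality in (1). Otherwise $R\le Ct^\beta$, and that inequality is trivial. The upper bound in (2) follows by integration.

*Lower bound.* For $y<0<x$ the kernel $G(z;x,y)$ factorizes. By stationarity and (1.1),

$$\mathbb{E}\int_0^\infty x\,|G(z;x,0)|^2dx=\mathbb{E}\int_0^\infty\!\!\int_{-\infty}^0|G(z;x,y)|^2\,dy\,dx=\frac{\mathbb{E}\,\tau(0)}{\eta^2}.$$

So (L), Lemma 2.10 and (2.14) give $\mathbb{E}\int|x|\,a_\eta\,dx\ge c\eta^{-\beta}$ for $\eta=\eta_j$ and large $j$.

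Let $D^*(T)=\sup_{t\le T}D(t)$. By Cauchy–Schwarz and subadditivity,

$$\langle|X|\rangle(t)\le CD(t)\le C(1+\eta t)\,D^*(1/\eta).$$

Thus $D^*(1/\eta_j)\ge c\eta_j^{-\beta}$, and hence $D^*(T)\ge cT^\beta$ for all large $T$. For $t\ge1$ and a large integer $n$,

$$c(nt)^\beta\le D^*(nt)\le nD(t)+D^*(t)\le nD(t)+Ct^\beta .$$

Fixing $n$ large enough gives $D(t)\ge ct^\beta$.

Together with $\langle X^4\rangle(t)\le Ct^{4\beta}$, the Paley–Zygmund inequality now gives $\rho_t(ct^\beta)\ge c$. This implies the lower bound in (2). □

We can now prove our main result.

*Proof of the Main Theorem.* By Proposition 1.1(v), it suffices to approximate a periodic finite-gap potential. After rescaling and adding a constant, it is a potential $V_0$ as in Section 2.2. This only changes $\varepsilon$ by a fixed factor.

Take $V$ from Theorem 2.6, with $k_0$ so large that $3m_{k_0}<\varepsilon$. By Lemma 2.3, its spectrum is a Cantor set of zero measure. Let $\nu(J)\ge\varepsilon$. We verify the hypotheses of Theorem 2.8, allowing constants to depend on $V$ and $J$.

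*Condition* (L). The interval $J$ contains the sets $\varphi(K)$ of two adjacent windows, one of each type. By (2.6), for every large integer $j$ one of the two has a level $n$ with $\ell_n=P^j$ and $p_n=P$.

Recall that $L\circ\varphi=mg$. By Theorem 2.1(v) and Koebe's theorem, there are at least $cP^j$ disjoint discs of radius $c_2P^{-\alpha j}$, with diameters in $J$, on which $L\le CP^{-j}$. So (L) holds with $\eta_j=\frac12c_2P^{-\alpha j}$.

*Condition* (U). We treat $u_+$; the case of $u_-$ is the same. Let $u=u_+\chi_{(0,\infty)}$. Then $(H-z)u=b$, where $b=-u_+(0)\delta_0'-u_+'(0)\delta_0$. The differential equation gives $|u_+(0)|+|u_+'(0)|\le C\|u\|$. So by (1.2), for $\zeta$ in a compact subset of the resolvent set,

$$|(H-\zeta)^{-1}b\,(x)|\le Ce^{-c|x|}\|u\|. \tag{2.15}$$

Consider the finitely many windows for which $\varphi(K)$ meets $J$. If $z$ lies in none of their sets $\varphi(\{|w|\le10\})$, then $\operatorname{dist}(z,\Sigma)\ge c$. In this case (2.15) with $\zeta=z$ shows that $N_+(\ell)\le\frac14N_+(0)$ for some $\ell\le C$.

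Otherwise $z=\varphi(w)$ with $|w|\le10$ and $|\operatorname{Im}w|\ge c\eta$. Let $F$ be the polynomial given by Theorem 2.1(iv) for the point $w$, and put $\tilde F=F\circ\varphi^{-1}$. The curve $\Gamma=\varphi(\{|w|=20\})$ surrounds $\varphi(K)$ and no other part of the spectrum. By the Bernstein–Walsh inequality, $|\tilde F|\le\exp(C\eta^{-\beta})$ on $\Gamma$.

Since $(H-\zeta)^{-1}u=(u-(H-\zeta)^{-1}b)/(z-\zeta)$, Cauchy's formula gives

$$\tilde F(H)\chi_{\varphi(K)}(H)\,u=\tilde F(z)\,u+\frac1{2\pi i}\oint_\Gamma\frac{\tilde F(\zeta)}{z-\zeta}\,(H-\zeta)^{-1}b\,d\zeta .$$

The left side has norm at most $\|u\|$, and $|\tilde F(z)|\ge4$. Restricting to $(\ell,\infty)$ and using (2.15), we get

$$4N_+(\ell)^{1/2}\le\big(1+Ce^{C\eta^{-\beta}-c\ell}\big)N_+(0)^{1/2}.$$

So in both cases $N_+(\ell)\le\frac14N_+(0)$ for $\ell=C\eta^{-\beta}$. This holds throughout the hull, and iterating it proves (U). □

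# Chapter 3

# Open Problems

We end with some questions that our method leaves unanswered.

***Problem 1.*** Does the Main Theorem hold for limit-periodic Schrödinger operators in $\ell^2(\mathbb{Z})$?

This is the setting of [15]. On the lattice, prescribing the spectrum produces a Jacobi matrix, and random phases do not make its off-diagonal entries constant.

***Problem 2.*** For $\beta=1/2$, can $V$ be chosen so that $\langle X^2\rangle(t)/t$ converges?

We have confined this ratio between two positive constants. Our length scales are powers of a single integer, so we expect it to oscillate in our examples.

***Problem 3.*** Can the lower bound in (1) hold for every starting point and for every $J$ that meets the spectrum?

We used $\nu(J)\ge\varepsilon$ only to find windows of both types in $J$. The average over the starting point enters through (1.1) and Lemma 2.9.

***Problem 4.*** Are the pauses needed for limit-periodicity?

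They enter the proof only through the estimate (2.9). If they can be omitted, then (L) holds in each window separately. More generally, one would like to know for which combs with rational slit positions a random choice of phases gives a limit-periodic potential.
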